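# Unirationality of Kummer varieties and generalized Kummer varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety of dimension at least two in characteristic $p>0$. We prove that $A/\pm1$ is unirational if and only if $A$ is supersingular. This extends Shioda's theorem on Kummer surfaces to all dimensions. We prove the same statement for the generalized Kummer varieties of an abelian surface, which establishes the unirationality conjecture of Fu and Li for this series of symplectic varieties. Finally, we determine all rational Kummer varieties. There is no restriction on $p$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. The *Kummer variety* of an abelian variety $A$ is $\operatorname{Km}(A)=A/\pm1$. If $A$ is a surface and $n\ge2$, the *generalized Kummer variety* $K_{n-1}(A)$ is the fibre over $0$ of the sum map $\operatorname{Hilb}^n(A)\to A$.

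### Previous results

*Kummer surfaces.* For odd $p$, Shioda [S2] proved that the Kummer surface of $A$ is unirational if and only if $A$ is supersingular. For $p=2$, Shioda [S1] and Katsura [Ka] proved that it is rational if $A$ is supersingular, and birational to a K3 surface otherwise. Katsura and Kondō [KK] constructed the Jacobian Kummer surfaces of every 2-rank from quadratic line complexes. Their paper is the starting point of this one.

*Kummer varieties of higher dimension.* Rational curves on $\operatorname{Km}(A)$ come from elliptic and hyperelliptic curves mapping to $A$. Such curves are rigid up to translation in characteristic zero (Pirola [P]). Oort and de Jong [OJ] studied them in positive characteristic. For $p=2$, Schilson [Sc] computed the singularities of $\operatorname{Km}(A)$ when $A$ is ordinary or a product of elliptic curves, and discussed the rationality problem for supersingular $A$. I know of no earlier extension of Shioda's theorem to dimension at least three.

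*Symplectic varieties.* Fu and Li [FL] conjectured that supersingular symplectic varieties are unirational. For K3 surfaces of Artin invariant at most nine, and hence for their Hilbert schemes, this was recently proved by Zou [Z]. For O'Grady's sixfolds with $p$ odd it was proved by Fu, Li and Zou [FLZ]. For generalized Kummer varieties of dimension greater than two, the best known result is rational chain connectedness [FL, Proposition 6.7].

### New results

**Theorem A.** *Let $A$ be an abelian variety of dimension $g\ge2$ over $k$. The following are equivalent:*

1. *$A$ is supersingular;*
2. *$\operatorname{Km}(A)$ is unirational;*
3. *$\operatorname{Km}(A)$ is uniruled.*

**Theorem B.** *Let $A$ be an abelian surface over $k$ and let $n\ge2$. The following are equivalent:*

1. *$A$ is supersingular;*
2. *$K_{n-1}(A)$ is unirational;*
3. *$K_{n-1}(A)$ is uniruled.*

The next theorem extends the Shioda–Katsura classification in characteristic two to all dimensions. Exactly one new rational variety appears.

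**Theorem C.** *Let $\dim A\ge2$. Then $\operatorname{Km}(A)$ is rational if and only if $p=2$ and $A$ is either a supersingular surface or a superspecial threefold. In every other case $\operatorname{Km}(A)$ has canonical singularities and is not separably uniruled.*

**Corollary 1.1.** *Let $A$ be a supersingular abelian surface. Let $v$ be a Mukai vector of positive rank with $\langle v,v\rangle=2n\ge4$ and $p\nmid n$, and let $H$ be a polarization that is general with respect to $v$ in the sense of [FL]. Then the Albanese fibre of the moduli space $M_H(v)$ of semistable sheaves is unirational.*

Indeed, by [FL, Theorem 1.3(ii)] this fibre is birational to $K_{n-1}(A')$ for some supersingular surface $A'$.

**Corollary 1.2.** *Every finite subset of a supersingular abelian variety of dimension at least two lies on an irreducible curve whose normalization is hyperelliptic.*

We do not treat deformations of $K_{n-1}(A)$ that are not birational to a generalized Kummer variety.

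### Methods

The main content of Theorems A and B is the implication (1)⇒(2). For Theorem A we fibre a cover of $\operatorname{Km}(A)$ in Artin–Schreier curves of genus zero (§2). Inseparable base change is used as in Shioda's work. Fibre products of Artin–Schreier covers were used to construct supersingular curves by van der Geer and van der Vlugt [GV].

For Theorem B we first show that a single nonconstant family of dominant rational self-maps, parametrized by a line, forces unirationality (§3). We then construct such a family (§4). It combines the pencil of quotients $E^2/\alpha_p$ of Oort and Moret-Bailly [O2, MB] with a Fourier–Mukai map of the kind studied by Mukai and Yoshioka [Mk, Y]. Zou's proof for K3 surfaces also exploits a rational family of supersingular surfaces; there it is used to move a rational curve.

The converse implications are proved by a cohomological argument in §5, and Theorem C is proved in §6.

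### Conventions

An abelian variety is *supersingular* if it is isogenous to $E^g$, where $E$ is any fixed supersingular elliptic curve. Equivalently, all its Newton slopes are $1/2$ [O1]. It is *superspecial* if it is isomorphic to a product of supersingular elliptic curves.

A variety $Y$ is *uniruled* if there is a dominant rational map $\mathbb P^1\times T\dashrightarrow Y$ with $\dim T=\dim Y-1$. It is *separably uniruled* if this map can be chosen separable. To prove that $Y$ is unirational, it suffices to dominate it by an affine space of any dimension.

Put
$$B_n(A)=\ker(A^n\xrightarrow{\ \mathrm{sum}\ }A)=A\otimes\Lambda,\qquad \Lambda=\ker(\mathbb Z^n\to\mathbb Z),\qquad Y_n(A)=B_n(A)/S_n .$$
Thus $Y_2(A)=\operatorname{Km}(A)$.

Let $A$ be a surface. Translations permute the fibres of $\operatorname{Hilb}^n(A)\to A$ transitively. So each fibre has pure dimension $2n-2$ and meets the divisor of nonreduced subschemes in dimension $2n-3$. Hence the fibres are irreducible and birational to $Y_n(A)$, even when $p\mid n$.

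An isogeny $A\to A'$ induces a finite surjection $Y_n(A)\to Y_n(A')$. All conditions in Theorems A and B are therefore invariant under isogeny.

## 2. Supersingular Kummer varieties are unirational

**Lemma 2.1.** *Let $F$ be a perfect field of characteristic $p$ and let $u$ be transcendental over $F$. Suppose that*
$$z_i^p-z_i=\gamma_i u+\delta_i\qquad(1\le i\le r),$$
*where $\gamma_i,\delta_i\in F$ and the $\gamma_i$ are linearly independent over $\mathbb F_p$. Then $F(u,z_1,\dots,z_r)$ is a rational function field in one variable over $F$.*

*Proof.* We use induction on $r$, the case $r=0$ being clear. The first equation gives $u\in F(z_1)$. For $i\ge2$ put $\varepsilon_i=\gamma_i/\gamma_1$ and $z_i'=z_i-\varepsilon_i^{1/p}z_1$. Then
$$z_i'^{\,p}-z_i'=(\varepsilon_i^{1/p}-\varepsilon_i)z_1+\delta_i-\varepsilon_i\delta_1 .$$
The map $\varepsilon\mapsto\varepsilon^{1/p}-\varepsilon$ is $\mathbb F_p$-linear with kernel $\mathbb F_p$, and $1,\varepsilon_2,\dots,\varepsilon_r$ are independent. So the new coefficients of $z_1$ are independent. Apply the induction hypothesis with $z_1$ in place of $u$. ∎

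**Proof of Theorem A, (1)⇒(2).** We may assume $A=E^g$.

*Suppose $p$ is odd.* Let $C$ be the smooth projective curve $y^2=x^p-x$, with hyperelliptic involution $\iota$. It has positive genus and is a quotient of $x^p-x=w^{p+1}$. The latter is isomorphic to the Fermat curve of degree $p+1$, whose Jacobian is supersingular [SK].

Compose the Abel–Jacobi map based at infinity with a surjection $\operatorname{Jac}(C)\to E$. This gives a nonconstant map $C\to E$ carrying $\iota$ to $-1$. Hence the quotient $C^g/\iota$ by the diagonal involution dominates $\operatorname{Km}(E^g)$.

Put $c_i=y_i/y_1$ and $u=y_1^2$. The elements $u,c_2,\dots,c_g$ are algebraically independent, and
$$k(C^g)^\iota=k(c_2,\dots,c_g,u,x_1,\dots,x_g),\qquad x_i^p-x_i=c_i^2u .$$
Let $F$ be the perfect closure of $k(c_2,\dots,c_g)$. Since $1,c_2^2,\dots,c_g^2$ are independent over $\mathbb F_p$, Lemma 2.1 gives $k(C^g)^\iota\subset F(s)$ for some $s$. By finite generation, there is an $e$ with
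$$k(C^g)^\iota\subset k(c_2^{1/p^e},\dots,c_g^{1/p^e},s).$$
The field on the right is purely transcendental over $k$.

*Suppose $p=2$.* Take $E:y^2+y=x^3$, on which $-1$ acts by $y\mapsto y+1$. The function field of $\operatorname{Km}(E^g)$ is generated by
$$u=x_1,\qquad c_i=x_i+x_1,\qquad z_i=y_i+y_1\qquad(2\le i\le g),$$
and $z_i^2+z_i=c_iu^2+c_i^2u+c_i^3$. Let $F$ be the perfect closure of $k(c_2,\dots,c_g)$ and put $z_i'=z_i+c_i^{1/2}u$. Then
$$z_i'^{\,2}+z_i'=(c_i^2+c_i^{1/2})u+c_i^3 .$$
The coefficients of $u$ are independent over $\mathbb F_2$, so we conclude as before. ∎

**Proof of Corollary 1.2.** Enlarge the finite set so that it contains $A[\ell]$ for a prime $\ell\ne p$. It then lies on no translate of an elliptic curve. Let $y_1,\dots,y_r$ be its image in $\operatorname{Km}(A)$, and let $f:\mathbb A^g\dashrightarrow\operatorname{Km}(A)$ be dominant.

Choose formal arcs on the closure of the graph of $f$ in $\mathbb P^g\times\operatorname{Km}(A)$. They give points $a_i\in k((\tau))^g$ in the domain of $f$ such that $f(a_i)$ specializes to $y_i$. This property is open in the $\tau$-adic topology. Approximate the $a_i$, at $r$ distinct places, by one element of $k(\mathbb P^1)^g$. We obtain a rational curve on $\operatorname{Km}(A)$ through all the $y_i$.

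Since $A$ contains no rational curve, the inverse image of this curve is irreducible and of degree two over it. By the choice of the finite set, its geometric genus is at least two. ∎

## 3. A criterion for unirationality

Fix $n\ge2$ and an elliptic curve $E$. Put
$$S=E\times E,\qquad B=B_n(S)=E\otimes(\mathbb Z^2\otimes\Lambda),\qquad Y=B/S_n,\qquad N=2n-2 .$$
Let $\Gamma$ be the monoid of integral $2\times2$ matrices with nonzero determinant. It acts on $B$ by isogenies commuting with $S_n$, and hence on $Y$ by finite surjective maps.

**Lemma 3.1.** *Let $k\subset F\subset k(Y)$ be a field with $\gamma^*F\subset F$ for all $\gamma\in\Gamma$. Then either $F=k$ or $k(Y)$ is algebraic over $F$.*

*Proof.* Let $e=\operatorname{trdeg}_kF$ and let $F'$ be the algebraic closure of $F$ in $k(B)$. The field $F'$ is stable under $S_n\times\mathrm{GL}_2(\mathbb Z)$. For every $m\ge1$ it is also the algebraic closure in $k(B)$ of $[m]^*F\subset F$. Translation by an $m$-torsion point fixes $[m]^*F$ pointwise, so it preserves $F'$.

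Let $R\subset B\times B$ be the closure of the image of $\operatorname{Spec}(k(B)\otimes_{F'}k(B))$. It has dimension $2N-e$ and contains the diagonal. It is irreducible because $F'$ is algebraically closed in $k(B)$. It is stable under diagonal translation by torsion points, and hence, by density, under all diagonal translations. Therefore
$$R=\{(x,y):y-x\in D\}$$
for an irreducible closed subset $D\ni0$ of dimension $N-e$.

Choose a dominant rational map $\varphi$ from $B$ to a variety with function field $F'$. For general $x$, the set $x+D$ is the closure of the fibre of $\varphi$ through $x$. So $x+D=y+D$ for general $(x,y)\in R$. Thus a dense subset of $D$ stabilizes $D$, and $D$ is an abelian subvariety.

This subvariety is stable under $S_n\times\mathrm{GL}_2(\mathbb Z)$, which acts absolutely irreducibly on $\mathbb Q^2\otimes\Lambda$. By Burnside's theorem, $D\subset E^N$ is stable under a subring of finite index in $M_N(\mathbb Z)$. If $D\ne0$, it surjects onto some coordinate factor. Applying multiples of the matrix units then shows that it contains every coordinate factor. Hence $D=0$ or $D=B$, that is, $e=N$ or $e=0$. ∎

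Call a rational map $\Phi:\mathbb A^r\times Y\dashrightarrow Y$, $(t,y)\mapsto\Phi_t(y)$, a *family* if $\Phi_t$ is dominant for general $t$. Families can be composed, using independent parameters. The elements of $\Gamma$ are families with $r=0$.

For a generic point $(t,y)$ of $\mathbb A^r\times Y$, define
$$\operatorname{rank}\Phi=\operatorname{trdeg}_{k(y)}k(y,\Phi_t(y)).$$
Since $k(y)$ is algebraically closed in $k(y,t)$, the rank is zero exactly when $\Phi_t$ is independent of $t$.

**Proposition 3.2.** *If there is a family of positive rank, then $Y$ is unirational.*

*Proof.* Choose a family $\Phi$ of maximal rank $d>0$. For a generic point $y$ of $Y$, let $W_y\subset Y_{k(y)}$ be the closure of the image of $t\mapsto\Phi_t(y)$. It is geometrically integral of dimension $d$. Its Hilbert point defines a rational map $h:Y\dashrightarrow\operatorname{Hilb}(Y)$.

Let $\gamma\in\Gamma$, let $(s,t,y)$ be generic, and put $z=\gamma\Phi_t(y)$. Then $z$ is a generic point of $Y$ over $k$. Let $W'\subset Y_{k(y)}$ be the closure of the image of
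$$(s,t)\longmapsto\Phi_s(\gamma\Phi_t(y)).$$
It is geometrically integral, and $\dim W'\le d$ by maximality. Over $k(y,t)$ it contains $W_z$, which has dimension $d$. Hence $W_z=W'$, and
$$h(\gamma\Phi_t(y))\ \text{ is rational over }k(y). \tag{3.1}$$

Now consider the field
$$F=\{f\in k(Y): f(\gamma\Phi_t(y))\in k(y)\text{ for all }\gamma\in\Gamma\}.$$
It is stable under $\Gamma$. If $k(Y)$ were algebraic over $F$, then $\Phi_t(y)$ would be algebraic over $k(y)$, contrary to $d>0$. So $F=k$ by Lemma 3.1.

By (3.1), $F$ contains the function field of the image of $h$. Thus $h$ is constant and $W_y$ is defined over $k$. But $W_y$ contains $\Phi_t(y)$, which is a generic point of $Y$ over $k$. Therefore $W_y=Y_{k(y)}$. It follows that $t\mapsto\Phi_t(y_0)$ is dominant for general $y_0\in Y(k)$. ∎

## 4. A moving Fourier–Mukai map

Put $m=n-1$. In §4.1, $A$ is an abelian surface over an algebraically closed field $\Omega$. We write $\hat A$ for its dual and $P$ for the Poincaré bundle. Let $M$ be an ample line bundle on $A$ with $\chi(M)=m$.

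### 4.1. Curves through $n$ points

The sheaf $V=\mathrm{pr}_{2*}(\mathrm{pr}_1^*M\otimes P)$ is locally free of rank $m$ on $\hat A$. The effective divisors numerically equivalent to $M$ are parametrized by the projective bundle $\{M\}$ of lines in $V$. This bundle has dimension $M^2/2+1=n$.

We will use the following bound.

$(\ast)$ *An integral curve $C$ on $A$, over any algebraically closed extension of $\Omega$, is defined over a field of transcendence degree at most $C^2/2+1$ over $\Omega$.*

If $C^2>0$, then $C$ is ample and the preceding description applies to its numerical class. If $C^2=0$, then $C$ is a fibre of the quotient of $A$ by an elliptic subgroup, and that subgroup is defined over $\Omega$.

**Lemma 4.1.** *If $A$ is not a product of elliptic curves, the geometric generic member of $\{M\}$ is integral.*

*Proof.* Write this member as $\sum_{i=1}^r m_iC_i$, with distinct integral curves $C_i$. By $(\ast)$,
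$$\sum_i m_i^2\,\frac{C_i^2}{2}+\sum_{i<j}m_im_j\,(C_i\cdot C_j)+1=n\le\sum_i\Big(\frac{C_i^2}{2}+1\Big).$$
If $r=1$, this gives $m_1=1$.

If $r\ge2$, it gives $\sum_{i<j}C_i\cdot C_j\le r-1$. An ample divisor is connected, so $C_i\cdot C_j=1$ for some $i\ne j$. The intersection form is even, so by the Hodge index theorem one of these two curves has square zero. That curve is a fibre of a quotient map from $A$ onto an elliptic curve, and the other curve is a section. Hence $A$ is a product. ∎

Let $Z=(z_1,\dots,z_n)$ consist of distinct points of $A$. Evaluation of sections gives a map
$$e_Z:V\longrightarrow\bigoplus_{i=1}^nP_{z_i}$$
of bundles of ranks $n-1$ and $n$ on $\hat A$. Let $Z^\dagger\subset\hat A$ be the subscheme defined by its maximal minors. Its points are those $\alpha$ for which some divisor in $|M\otimes P_\alpha|$ contains $Z$. Translating these divisors shows that, as sets,
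$$(Z+a)^\dagger=Z^\dagger-\phi_M(a), \tag{4.1}$$
where $\phi_M:A\to\hat A$ is the polarization.

**Lemma 4.2.** *The rule $Z\mapsto Z^\dagger$ defines a dominant rational map from $Y_n(A)$ to a fibre of $\operatorname{Hilb}^n(\hat A)\to\hat A$. In particular, $Z^\dagger$ consists of $n$ distinct points for general $Z$.*

*Proof.* The incidence variety $\{(D,Z):z_i\in D\}\subset\{M\}\times A^n$ has dimension $2n$. So $Z^\dagger$ is finite for $Z$ in a dense open subset of $A^n$. The set of such $Z$ is invariant under translation, so it meets $B_n(A)$.

When $Z^\dagger$ is finite, the Hilbert–Burch theorem gives an exact sequence
$$0\to V\xrightarrow{e_Z}\bigoplus_iP_{z_i}\to I_{Z^\dagger}\otimes Q\to0,\qquad Q=P_{z_1+\dots+z_n}\otimes(\det V)^{-1}.$$
Apply Mukai's equivalence $\mathcal F:D^b(A)\to D^b(\hat A)$ [Mk] to $0\to I_Z\otimes M\to M\to M|_Z\to0$. We obtain
$$\mathcal F(I_Z\otimes M)\cong I_{Z^\dagger}\otimes Q\,[-1]. \tag{4.2}$$
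For a finite subscheme $W$ of an abelian surface, Riemann–Roch gives $\chi(I_W,I_W)=-2\operatorname{length}W$. Since $\mathcal F$ preserves the Euler pairing, $Z^\dagger$ has length $n$. We thus have an $S_n$-invariant rational map $B_n(A)\dashrightarrow\operatorname{Hilb}^n(\hat A)$.

Its composite with the sum map is a rational map of abelian varieties, hence a homomorphism followed by a translation. The homomorphism kills $(\sigma-1)B_n(A)$ for every $\sigma\in S_n$, and these subgroups generate $B_n(A)$. So the sum of $Z^\dagger$ is constant.

For $Z\in B_n(A)$ the bundle $Q$ does not depend on $Z$. By (4.2), $Z^\dagger$ therefore determines $I_Z$, and hence determines $Z$ up to order. So the image has dimension $2n-2$, and it is dense in the irreducible fibre containing it. ∎

For $n=2$ this is the classical switch between the nodes and the tropes of a Kummer surface.

### 4.2. Varying the surface in its isogeny class

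Let $E$ be a supersingular elliptic curve defined over $\mathbb F_p$, with Frobenius endomorphism $\pi$. Let $S$, $B$, $Y$ be as in §3. The ring $\mathcal O=\operatorname{End}(E_k)$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. We have $\mathcal O/\pi\mathcal O\cong\mathbb F_{p^2}$, and the degree reduces to the norm $\mathbb F_{p^2}\to\mathbb F_p$, which is surjective.

Choose $\beta\in\mathcal O$ with $\deg\beta\equiv-m\pmod p$, and put
$$H=\begin{pmatrix}p&\beta\pi\\ \overline{\beta\pi}&m+\deg\beta\end{pmatrix}.$$
This hermitian matrix is positive definite with determinant $pm$. Identify $\hat S$ with $S$ by the product polarization. Positive definite hermitian matrices over $\mathcal O$ are then the polarizations of $S$, and the determinant is the Euler characteristic [IKO, §2]. So $H=\phi_L$ for an ample line bundle $L$ on $S$ with $\chi(L)=pm$.

Every entry of $H$ has degree divisible by $p$. It is therefore zero or inseparable, and kills $\ker\pi\cong\alpha_p$. Thus
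$$\alpha_p\times\alpha_p\subset\ker\phi_L .$$

Let $\Omega$ be an algebraic closure of a rational function field in one variable over $k$. For $t\in\Omega\setminus k$, let $N_t\subset S_\Omega$ be the image of $\alpha_p\to\alpha_p\times\alpha_p$, $x\mapsto(x,tx)$. Let
$$f_t:S_\Omega\longrightarrow A_t=S_\Omega/N_t$$
be the quotient map. We need three properties.

* *$A_t$ is not a product of elliptic curves.* Otherwise the factors would be supersingular, hence defined over $k$. Homomorphisms between abelian varieties over $k$ are all defined over $k$. So $N_t$ would be defined over $k$, which it is not.

* *$L\cong f_t^*M_t$ for an ample line bundle $M_t$ with $\chi(M_t)=m$.* The commutator pairing of $L$ is trivial on every subgroup scheme of prime order in $\ker\phi_L$, and $L$ descends along every isotropic subgroup scheme [Mu, §23].

* *The dual isogeny $\hat f_t:\hat A_t\to\hat S_\Omega$ is bijective on geometric points.* Its kernel is the Cartier dual of $\alpha_p$, which is $\alpha_p$. In particular, $M_t$ is unique up to isomorphism.

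Using the operation $\dagger$ for the pair $(A_t,M_t)$, define
$$\Psi_t:S_\Omega^n\dashrightarrow\operatorname{Sym}^n\hat S_\Omega,\qquad Z\longmapsto\hat f_t\big((f_tZ)^\dagger\big).$$
Since $\hat f_t\phi_{M_t}f_t=\phi_L$, formula (4.1) gives
$$\Psi_t(Z+a)=\Psi_t(Z)-\phi_L(a). \tag{4.3}$$

**Lemma 4.3.** *If $t,t'\in\Omega\setminus k$ are distinct, then $\Psi_t|_B\ne\Psi_{t'}|_B$.*

*Proof.* Suppose the restrictions agree. Every point of $S^n$ is a diagonal translate of a point of $B$, so $\Psi_t=\Psi_{t'}$ by (4.3).

Let $Z$ be a geometric generic point of $S^n$ over $\Omega$, and let $\alpha$ be a point of the cycle $\Psi_t(Z)=\Psi_{t'}(Z)$. There is a divisor $D_0\in\{M_t\}$ such that $D=f_t^*D_0$ lies in $|L\otimes P_\alpha|$ and contains $Z$.

Let $\Omega_1$ be the algebraic closure of the field of definition of $D_0$ over $\Omega$. We have
$$\operatorname{trdeg}_\Omega\Omega_1\le n,\qquad \operatorname{trdeg}_{\Omega_1}\Omega_1(Z)\le n,\qquad \operatorname{trdeg}_\Omega\Omega(Z)=2n .$$
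So both inequalities are equalities. Thus $D_0$ is a geometric generic member of $\{M_t\}$, and $z_1,\dots,z_n$ are independent generic points of $D$ over $\Omega_1$.

By Lemma 4.1, $D_0$ is integral. Since $f_t$ is purely inseparable of degree $p$, either $D$ is integral or $D=pC$ with $C$ integral. In the second case $C^2/2=m/p$. By $(\ast)$, the curve $D_0=f_t(C)$ would then be defined over a field of transcendence degree at most $m/p+1<n$. Hence $D$ is integral.

Write $\alpha=\hat f_{t'}(\alpha')$ and consider
$$U=f_{t'}^*H^0(A_{t'},M_{t'}\otimes P_{\alpha'})\subset H^0(S,L\otimes P_\alpha).$$
This space has dimension $m$ and is defined over $\Omega_1$. Since $\alpha\in\Psi_{t'}(Z)$, after extension of scalars it contains a nonzero section vanishing on $Z$.

If restriction to $D$ were injective on $U$, then $m$ independent generic points of $D$ would impose $m$ independent conditions on $U$. No such section could then exist. So some nonzero element of $U$ vanishes on $D$. Its divisor is linearly equivalent to $D$, and hence equal to $D$.

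Thus $D$ is a pullback under both $f_t$ and $f_{t'}$. It is therefore invariant under both $N_t$ and $N_{t'}$. At a smooth point of $D$, the tangent line must contain the two distinct lines $\operatorname{Lie}N_t$ and $\operatorname{Lie}N_{t'}$. This is a contradiction. ∎

**Proof of Theorem B, (1)⇒(2).** We may assume $A=S$. Fix $t\in\Omega\setminus k$.

Because $M_t$ is unique, every $\sigma\in\operatorname{Aut}(\Omega/k)$ carries $\Psi_t$ to $\Psi_{\sigma(t)}$. By Galois descent, $\Psi_t|_B$ is defined over the perfect closure of $k(t)$. So it is defined over $k(s)$, where $s=t^{1/p^e}$ for some $e$. It is not defined over $k$: otherwise it would equal $\Psi_{t+1}|_B$, contrary to Lemma 4.3.

By Lemma 4.2, $\Psi_t|_B$ dominates a fibre of the sum map $\operatorname{Sym}^n\hat S\to\hat S$, say the fibre over $c$. We have $c\in\hat S(k(s))=\hat S(k)$. Choose $c_0\in\hat S(k)$ with $nc_0=c$. Translation by $-c_0$ and the isomorphism $\hat S\cong S$ identify this fibre birationally with $Y$ over $k$.

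We have obtained a dominant rational self-map of $Y_{k(s)}$ that is not defined over $k$. This is a family of positive rank. By Proposition 3.2, $Y$ is unirational, and so is $K_{n-1}(S)$. ∎

## 5. Uniruledness implies supersingularity

The implications (2)⇒(3) are clear. We prove (3)⇒(1) in both theorems.

Suppose there is a counterexample. Spread out the abelian variety and the uniruling over a finitely generated $\mathbb F_p$-algebra. The supersingular locus is closed, by Grothendieck's specialization theorem [Kz, Theorem 2.3.1]. So a general closed fibre is again a counterexample, and we may assume $k=\overline{\mathbb F}_p$.

Cohomology has coefficients in $\overline{\mathbb Q}_\ell$, with $\ell\ne p$. Let $B$ be an abelian variety and $G$ a finite group of automorphisms of $B$, all defined over $\mathbb F_q$. Call $\tau\in H^2(B)^G$ *non-Tate* if it is a Frobenius eigenvector whose eigenvalue is not $q$ times a root of unity. This property persists when $q$ is replaced by a power.

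**Lemma 5.1.** *Suppose $B/G$ is uniruled, and let $d=\dim B$. Then every product of $d$ non-Tate classes is zero. The products of $d-1$ non-Tate classes span a space of dimension at most one.*

*Proof.* Let $\varphi:\mathbb P^1\times T\dashrightarrow B/G$ be dominant, with $\dim T=d-1$. By de Jong's theorem on alterations [dJ], we may take $T$ smooth and projective. Then $\varphi$ is defined on an open set $U$ whose complement has codimension at least two.

A further alteration gives a smooth projective $d$-fold $W$ and surjective morphisms $a:W\to B$ and $b:W\to\mathbb P^1\times T$ that are compatible over $B/G$. Let $\rho:W\to T$ be the induced map. Enlarge $q$ so that everything is defined over $\mathbb F_q$.

Let $\tau\in H^2(B)^G=H^2(B/G)$ be non-Tate. By purity,
$$H^2(U)=H^2(\mathbb P^1\times T)=H^2(T)\oplus\overline{\mathbb Q}_\ell(-1).$$
Comparing eigenvalues, $\varphi^*\tau$ comes from a class $\tau'\in H^2(T)$ with the same eigenvalue. The class $a^*\tau-\rho^*\tau'$ vanishes on $b^{-1}(U)$, so it is a linear combination of divisor classes. Its eigenvalue then forces it to be zero.

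The lemma follows because $a^*$ is injective, $H^{2d}(T)=0$ and $\dim H^{2d-2}(T)=1$. ∎

Frobenius acts semisimply on $H^1(A)$. Its eigenvalues come in pairs $\alpha$ and $\bar\alpha=q/\alpha$. Replacing $q$ by a power, we may assume that they generate a torsion-free multiplicative group. By Tate's theorem [T], $A$ has a supersingular isogeny factor if and only if some eigenvalue satisfies $\alpha^2=q$. It is supersingular if and only if they all do.

**Proof of Theorem B, (3)⇒(1).** Let $A$ be a surface that is not supersingular. Choose an eigenbasis $e_1,\dots,e_4$ of $H^1(A)$ with eigenvalues $\alpha,\beta,q/\alpha,q/\beta$, where $\alpha^2\ne q$. After exchanging $e_2$ and $e_4$ if necessary, we have $\alpha\beta\ne q$.

On $B=B_n(A)$, the classes
$$\tau_1=\sum_{i=1}^n\mathrm{pr}_i^*(e_1e_2),\qquad \tau_2=\sum_{i=1}^n\mathrm{pr}_i^*(e_3e_4)$$
are $S_n$-invariant and non-Tate. View $\tau_1+\tau_2$ as an alternating form on $H^1(B)^\vee=H^1(A)^\vee\otimes\Lambda$. It is the tensor product of a symplectic form with the standard positive definite form on $\Lambda$, so it is nondegenerate. Hence $(\tau_1+\tau_2)^{\dim B}\ne0$. By Lemma 5.1, $Y_n(A)$ is not uniruled. ∎

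**Proof of Theorem A, (3)⇒(1).** Uniruledness passes from $\operatorname{Km}(A)$ to $\operatorname{Km}(A')$ for every nonzero quotient $A'$ of $A$. Indeed, the general fibres of $\operatorname{Km}(A)\to\operatorname{Km}(A')$ are isomorphic to fibres of $A\to A'$, and so contain no rational curves.

Suppose that $\operatorname{Km}(A)$ is uniruled and that $A$ is not supersingular. Up to isogeny write $A=A_0\times E^r$, where $E$ is supersingular and $A_0\ne0$ has no supersingular factor. If $\dim A_0=1$, the quotient $A_0\times E$ contradicts the case $n=2$ just proved. So we may replace $A$ by $A_0$, still of dimension $g\ge2$.

Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. No eigenvalue is now real. Choose an eigenbasis $e_1,\dots,e_g,e_1',\dots,e_g'$ of $H^1(A)$ such that the eigenvalues of the $e_i$ lie in the upper half-plane and those of the $e_i'$ in the lower half-plane. For $i\ne j$, the classes $e_ie_j$ and $e_i'e_j'$ are invariant under $-1$ and non-Tate.

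If $g$ is even, $e_1\cdots e_g\,e_1'\cdots e_g'$ is a nonzero product of $g$ such classes. If $g$ is odd, omit one $e_i$ and one $e_j'$ from this product. This gives $g^2$ linearly independent products of $g-1$ such classes. Both cases contradict Lemma 5.1. ∎

## 6. Rational Kummer varieties

Let $g=\dim A\ge2$, let $\iota=-1$, and let $\omega$ be a nonzero invariant $g$-form on $A$. The map $A\to\operatorname{Km}(A)$ is étale outside the finite set $A[2]$. Hence $\omega^{\otimes2}$ descends and trivializes twice the canonical class of $\operatorname{Km}(A)$. The singularities are canonical exactly when this form has no pole along any divisorial valuation of $k(\operatorname{Km}A)$.

In that case $\operatorname{Km}(A)$ is not separably uniruled. To see this, let $\mathbb P^1\times T\dashrightarrow\operatorname{Km}(A)$ be a separable uniruling, with $T$ smooth. Each prime divisor of the source restricts to a divisorial valuation of the target. So $\omega^{\otimes2}$ pulls back to a nonzero regular bicanonical form on $\mathbb P^1\times T$, which is impossible.

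If $p$ is odd, blowing up $A[2]$ and taking the quotient resolves $\operatorname{Km}(A)$ with discrepancies $(g-2)/2\ge0$. This proves Theorem C for odd $p$. From now on $p=2$, so $\omega$ itself descends.

**Proposition 6.1.** *If $\operatorname{Km}(A)$ is not canonical, then $A$ is a supersingular surface or a superspecial threefold.*

*Proof.* Let $v$ be a divisorial valuation of $k(\operatorname{Km}A)$ with $\operatorname{ord}_v\omega<0$. Let $w$ be a normalized valuation of $k(A)$ above it. Since $\operatorname{ord}_w\omega\ge0$, the extension $\mathcal O_v\subset\mathcal O_w$ is not étale. So $\iota$ fixes $w$, and the centre of $w$ is a point of $A[2]$. After a translation we may assume that the centre is $0$.

*Step 1: three inequalities.* Write $\mathcal O_w=\mathcal O_v\oplus\mathcal O_v\theta$. Let $e\in\{1,2\}$ be the ramification index and $\delta=w(\theta+\iota\theta)$ the exponent of the different. Put
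$$a=1+\operatorname{ord}_w\omega,\qquad \lambda=\delta-e+1 .$$
The Hurwitz formula $\operatorname{ord}_w\omega=e\operatorname{ord}_v\omega+\delta$ gives
$$a\le\lambda. \tag{6.1}$$

If $f=b+c\theta$ with $b,c\in\mathcal O_v$, then $w(f)\le w(c)+e-1$ and $f+\iota f=c(\theta+\iota\theta)$. Hence
$$w(f+\iota f)\ge w(f)+\lambda\qquad(f\in\mathcal O_w). \tag{6.2}$$

Let $x_1,\dots,x_g$ be any regular system of parameters of $\mathcal O_{A,0}$. The form $d\log x_1\wedge\dots\wedge d\log x_g$ has at most a simple pole along $w$. Therefore
$$\sum_iw(x_i)\le a. \tag{6.3}$$

*Step 2: the fixed scheme.* Let $I\subset\mathcal O_{A,0}$ be the ideal of $A[2]$, which is the fixed scheme of $\iota$. Since $d[2]=0$, this ideal lies in the square of the maximal ideal. The coordinate ring of a connected finite group scheme over a perfect field is a truncated polynomial ring with $p$-power exponents [W, §14.4]. So we can choose the parameters such that
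$$I=(x_1^{2^{h_1}},\dots,x_g^{2^{h_g}}),\qquad 1\le h_1\le\dots\le h_g,\qquad \sum_i h_i\le2g .$$
The ideal $I$ is also generated by the elements $f_i=x_i+\iota x_i$.

Let $\mu>0$ be the minimum of $w$ on $I$. Then $w(x_i)\ge2^{-h_i}\mu$. Combining this with (6.1)–(6.3), we get
$$\mu\sum_i2^{-h_i}\le\sum_iw(x_i)\le a\le\lambda\le\mu-\min_iw(x_i)\le\mu(1-2^{-h_g}). \tag{6.4}$$
By convexity, $\sum_i2^{-h_i}\ge g/4$. Hence $g\le3$, and the only tuples $(h_i)$ allowed by (6.4) are
$$(1,2),\quad(1,3),\quad(2,2),\quad(1,2,3),\quad(2,2,2).$$

*Step 3: excluding $(1,2)$ and $(1,2,3)$.* In these cases equality holds throughout (6.4). Thus
$$w(x_i)=2^{-h_i}\mu,\qquad a=\sum_iw(x_i),\qquad \lambda=\mu-w(x_g).$$
By (6.2), $w(f_i)>\mu$ for $i<g$. So every element of $I$ is a constant multiple of $f_g$ modulo elements of value greater than $\mu$.

Both $x_1^2$ and $x_2^4$ lie in $I$ and have value $\mu$. Hence $w(x_1^2+c^2x_2^4)>\mu$ for some $c\in k$. This means that $w(x_1+cx_2^2)>w(x_1)$. Replacing $x_1$ by $x_1+cx_2^2$ contradicts (6.3).

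*Step 4: the remaining tuples.* For $(1,3)$ and $(2,2)$, the group scheme $A[2]$ is connected. So $A$ is a surface of 2-rank zero, and is supersingular.

For $(2,2,2)$, the group scheme $A[2]$ is the kernel of the second iterate of Frobenius. Verschiebung therefore agrees with Frobenius up to an isomorphism, and the kernel of Frobenius is $\alpha_2^3$. By Oort's theorem [O2], an abelian variety of dimension $g$ containing $\alpha_p^g$ is superspecial. ∎

Supersingular Kummer surfaces in characteristic two are rational [S1, Ka]. The only supersingular elliptic curve in characteristic two is $E:y^2+y=x^3$. So the following proposition completes the proof of Theorem C.

**Proposition 6.2.** *In characteristic two, $\operatorname{Km}(E^3)$ is rational.*

*Proof.* As in §2, the function field is $k(u,v_2,z_2,v_3,z_3)$, where each pair $(v,z)=(v_i,z_i)$ satisfies $z^2+z=u^3+v^3$. This equation can be written
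$$(z+uv)^2+(z+uv)=(u^2+v)(v^2+u).$$
Put $r=(z+uv)/(u^2+v)$ and $w=v+ru$. The equation becomes $r^2(u^2+v)+r=v^2+u$, that is,
$$(r^3+1)u=w^2+r^2w+r .$$
Let $\zeta$ be a primitive cube root of unity. Define $x$ by $w=\zeta r^2+(r^3+1)x$, and put $X=rx+1$. Then $u=(r^3+1)x^2+r^2x+r$, and so
$$ux=x^3+X^3+1 .$$
All these substitutions are birational.

Apply them to both pairs, obtaining $(x,X)$ and $(y,Y)$. The function field of $\operatorname{Km}(E^3)$ is then generated by $x,X,y,Y$, with
$$y(x^3+X^3+1)=x(y^3+Y^3+1).$$
Put $s=y/x$ and $\kappa=k(s)$. After homogenizing, our field is the function field of the smooth cubic surface
$$\Sigma:\quad s\big(X^3+(1+s)^2x^3\big)=Y^3+(1+s)W^3$$
over $\kappa$. It suffices to show that $\Sigma$ is rational over $\kappa$.

Let $\kappa'=\kappa(\theta)$ with $\theta^3=1+s$. This is a cyclic cubic extension, and its norm satisfies
$$\mathrm N(1+\theta)=s,\qquad \mathrm N(X+\theta^2x)=X^3+(1+s)^2x^3,\qquad \mathrm N(Y+\theta W)=Y^3+(1+s)W^3 .$$
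Hence
$$\xi=\frac{Y+\theta W}{(1+\theta)(X+\theta^2x)}$$
defines a rational map from $\Sigma$ to the two-dimensional torus $T$ of elements of norm one in $\kappa'$.

Given $\xi$, the relation $Y+\theta W=\xi(1+\theta)(X+\theta^2x)$ is a system of three linear equations in four unknowns. It has a unique projective solution unless
$$\xi(1+\theta)\langle1,\theta^2\rangle=\langle1,\theta\rangle,$$
in which case the solutions form a line. In $\kappa'\otimes\bar\kappa=\bar\kappa^3$, each of the planes $\langle1,\theta^2\rangle$ and $\langle1,\theta\rangle$ is defined by a linear form with three nonzero coefficients. So the exceptional condition determines $\xi$ up to a scalar, and holds at only finitely many points of $T$. Solving the linear system therefore gives a rational inverse, and $\Sigma$ is birational to $T$.

By Hilbert's Theorem 90, $T\cong(\operatorname{Res}_{\kappa'/\kappa}\mathbb G_m)/\mathbb G_m$. This is an open subset of $\mathbb P^2_\kappa$. ∎
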